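\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbf{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
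\newcommand{\lek}{\preccurlyeq}
\newcommand{\rest}{{\restriction}}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\cf}{cf}

\title[The main gap for modules]{Infinitary Logic and the Main Gap for Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shelah asked whether the modules satisfying an infinitary sentence obey a main gap. We prove in ZFC that they do for every sentence of $\cL_{\infty,\omega}$, and more generally for every abstract elementary class of modules over any ring. Either every member of the class is a direct sum of modules of bounded size, or the class has $2^\lambda$ non-isomorphic members in every large cardinal $\lambda$. It follows that Shelah's categoricity conjecture holds for all such classes, with the conjectured threshold. We also show, without large cardinals, that these classes have no large maximal models, and that they are stable whenever they have amalgamation.
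\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

For a class $\K$ of structures, let $\dot I(\lambda,\K)$ be the number of isomorphism types of members of $\K$ of cardinality $\lambda$. The class is \emph{categorical} in $\lambda$ if this number is $1$. A \emph{main gap} theorem says that either the members of $\K$ can be described by cardinal invariants, or $\dot I(\lambda,\K)$ takes the largest possible value $2^\lambda$ for all large $\lambda$. Shelah \cite{Sh:c} proved such a theorem for countable first order theories. Its extension to infinitary sentences and to abstract elementary classes (AECs) is a central aim of non-elementary classification theory, see \cite{Sh:intro}.

For modules the first order picture is classical. Garavaglia \cite{Gar} decomposed the totally transcendental modules into indecomposables, and the uncountable models of a complete theory of modules are counted in Ziegler \cite{Zie} and Prest \cite{Pr}. In \cite{Sh:977}, Shelah began the corresponding study of infinitary logic, and proved an elimination of quantifiers with parameters. Asgharzadeh, Golshani and Shelah \cite{AGS} continued this work. They analysed the subgroups defined by infinitary formulas, and deduced that large modules are not absolutely co-Hopfian. The following problem is posed at the start of this programme.

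\begin{problem}[Shelah, {\cite[Question 0.2]{Sh:977}}]\label{prob}
Let $\psi$ be an infinitary sentence in the language of $R$-modules. Is it true that either all modules satisfying $\psi$ can be characterized by cardinal invariants, or there are many complicated ones?
\end{problem}

We answer Problem \ref{prob} positively for $\cL_{\infty,\omega}$, and in fact for all AECs of modules. Nothing is assumed about the ring or the strong submodule relation. We do not assume amalgamation, tameness, or closure under direct sums.

\begin{theorem}\label{main}
Let $\K$ be an AEC of $R$-modules, and let $\kappa\geq \LS(\K)+|R|$. There is an infinite cardinal $\mu<\beth_{(2^\kappa)^+}$ such that exactly one of the following holds.
\begin{enumerate}[(A)]
\item Every member of $\K$ is a direct sum of modules of cardinality at most $\mu$. In particular, it is determined by at most $2^\mu$ multiplicities, and $\dot I(\aleph_\alpha,\K)\leq(|\alpha|+\aleph_0)^{2^\mu}$ for all $\alpha$.
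\item $\dot I(\lambda,\K)=2^\lambda$ for every cardinal $\lambda\geq\mu^{+4}$, regular or singular.
\end{enumerate}
If $\K$ is the AEC given by a sentence of $\cL_{\kappa^+,\omega}$, then one can take $\mu<\beth_{\kappa^+}$.
\end{theorem}

The theorem and its proof have the following consequences.

\begin{theorem}\label{conseq}
Let $\K$ be as in Theorem \ref{main}. The cardinal $\mu$ can be chosen so that, in addition:
\begin{enumerate}[(1)]
\item If $\K$ is categorical in some $\lambda>2^\mu+\mu^{+3}$, then it is categorical in every $\lambda>2^\mu$.
\item Every $N\in\K$ with $|N|>\mu$ has a proper strong extension in each cardinality $\geq|N|$.
\item Let $\lambda=\lambda^\mu$ be infinite. Then no member of $\K$ realizes more than $\lambda$ Galois types over a strong submodule of cardinality $\lambda$. Hence if $\K$ has amalgamation, it is stable in $\lambda$.
\end{enumerate}
\end{theorem}

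Shelah's categoricity conjecture predicts that categoricity in one cardinal $\geq\beth_{(2^\kappa)^+}$ implies categoricity in all of them. For sentences of $\cL_{\omega_1,\omega}$ the predicted threshold is $\beth_{\omega_1}$. Clause (1) proves both forms for modules. It was known for several concrete classes by Mazari-Armida \cite{Ma2}, and in a version for deconstructible classes by \v{S}aroch and Trlifaj \cite{ST}. For arbitrary AECs, the recent preprint \cite{O1} gives a transfer above some threshold. On the other hand, \cite{O2} gives a counterexample to the predicted threshold under CH.

Clause (3) concerns a question of Mazari-Armida \cite[Question 2.12]{Ma1}. Paolini and Shelah \cite{PS} found unstable AECs of abelian groups, see also \cite{HMW}. They also showed that an AEC of modules with amalgamation is stable if there is a strongly compact cardinal above its L\"owenheim--Skolem number. Clause (3) needs no such cardinal. For further work on stability, see \cite{BM} and \cite{CP}.

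The paper is arranged as follows. Section 2 deals with infinitary equivalence of bounded depth. Its main result, Theorem \ref{split}, says that a sufficiently pure extension cannot be distinguished from a split one. As a result, each $N\in\K$ gives rise to a module $S$ of bounded size, and to a model to which copies of $S$ can be added freely without leaving $\K$.

The dividing line is whether the direct summands of $S^{(\mu)}$ are closed under unions of chains. Section 3 treats the case where they are, and obtains direct decompositions. Section 4 treats the other case. There we glue copies of a bad chain along two trees at once, and find an invariant which reads off both trees. The second tree is what allows us to handle singular cardinals. Theorems \ref{main} and \ref{conseq} are proved in Section 5.

We work in ZFC. Throughout, $R$ is a ring with $1$, modules are left $R$-modules, and $\kappa\geq|R|+\aleph_0$. The word \emph{small} means of cardinality at most $\kappa$. We write $Y^{(\lambda)}$ for the direct sum of $\lambda$ copies of $Y$, and $\Add(Y)$ for the class of direct summands of such sums. For background we refer to \cite{Bal} and \cite{EM}.

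\section{Infinitary equivalence of modules}

We first recall the back-and-forth relations. We then show that one of them controls a given AEC, and finally we apply them to pure extensions.

\subsection{Purity and back-and-forth relations}

Let $\rho\geq\kappa$. A submodule $M\subseteq N$ is \emph{$\rho^+$-pure} if every system of at most $\rho$ linear equations with constants in $M$ which is solvable in $N$ is solvable in $M$. Equivalently, every homomorphism from a module of cardinality $\leq\rho$ to $N/M$ lifts to $N$. The next fact is immediate from these two descriptions.

\begin{fact}\label{pure}
Let $M\subseteq P\subseteq N$, and let ``pure'' mean $\rho^+$-pure.
\begin{enumerate}[(a)]
\item If $M$ is pure in $N$, it is pure in $P$. If $P$ is pure in $N$, then $P/M$ is pure in $N/M$. If $M$ is pure in $N$ and $P/M$ is pure in $N/M$, then $P$ is pure in $N$.
\item If $M$ is pure in $N$, and $N/M$ is a summand of a direct sum of modules of cardinality $\leq\rho$, then $M$ is a summand of $N$.
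\item If $\lambda=\lambda^\rho$ is infinite, every subset of $N$ of cardinality $\leq\lambda$ lies in a pure submodule of cardinality $\leq\lambda$.
\end{enumerate}
\end{fact}

\begin{definition}
Let $M,N$ be modules and let $\alpha$ be an ordinal.
\begin{enumerate}[(1)]
\item An isomorphism $f$ from a small submodule of $M$ onto one of $N$ is an \emph{$\alpha$-isomorphism from $M$ to $N$} if the following holds for every $\beta<\alpha$. For each small $X\subseteq M$, the map $f$ extends to a $\beta$-isomorphism whose domain contains $X$. For each small $X\subseteq N$, it extends to one whose range contains $X$.
\item $M\equiv_\alpha N$ means that the map $0\to0$ is an $\alpha$-isomorphism from $M$ to $N$.
\item $M\prec_\alpha N$ means that $M$ is a submodule of $N$, and the identity of each small submodule of $M$ is an $\alpha$-isomorphism from $M$ to $N$.
\end{enumerate}
\end{definition}

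The $\alpha$-isomorphisms are closed under restriction, inversion and composition. They preserve the formulas of $\cL_{\infty,\kappa^+}$ of quantifier rank $\leq\alpha$. Two tuples of length $<\kappa^+$ have the same \emph{$\alpha$-type} if an $\alpha$-isomorphism sends one to the other.

\begin{fact}\label{bf}
Let $\chi:=\beth_{\alpha+1}(\kappa)$.
\begin{enumerate}[(a)]
\item There are at most $\chi$ many $\alpha$-types.
\item If $\lambda=\lambda^\kappa\geq\chi$, every subset of $N$ of cardinality $\leq\lambda$ lies in some $M\prec_\alpha N$ with $|M|\leq\lambda$. If $\lambda=\lambda^\chi$, we can also make $M$ be $\chi^+$-pure in $N$.
\item The direct sum of two $\alpha$-isomorphisms is an $\alpha$-isomorphism between the direct sums. So $M\prec_\alpha N$ implies $M\oplus W\prec_\alpha N\oplus W$.
\item If $\lambda_t,\lambda'_t>\kappa$ for all $t$, then $A\oplus\bigoplus_tY_t^{(\lambda_t)}\equiv_\alpha A\oplus\bigoplus_tY_t^{(\lambda'_t)}$.
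\end{enumerate}
\end{fact}

\begin{proof}
These are standard. Clauses (a) and (c) are inductions on $\alpha$. For (b), close off in $\kappa^+$ steps (resp.\ $\chi^+$ steps), so that for $\bar a$ in $M$, each $\alpha$-type in $N$ of a tuple $\bar a\bar c$ is realized with $\bar c$ in $M$. For (d), use the maps induced by the identity of $A$ and small partial bijections between the index sets.
\end{proof}

\subsection{The depth of an abstract elementary class}

An \emph{AEC of $R$-modules} is a class $\K$ of $R$-modules with a partial order $\lek$ which implies the submodule relation. Both must be invariant under isomorphisms and satisfy three axioms.
\begin{itemize}
\item \emph{Coherence}: if $M_0\subseteq M_1$ and $M_0,M_1\lek N$, then $M_0\lek M_1$.
\item \emph{Unions}: the union $M$ of a $\lek$-directed family $(M_i)$ is in $\K$, and $M_i\lek M$ for all $i$. If $M_i\lek N$ for all $i$, then $M\lek N$.
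\item \emph{L\"owenheim--Skolem}: there is an infinite cardinal $\LS(\K)$ such that each $X\subseteq N\in\K$ lies in some $M\lek N$ with $|M|\leq|X|+\LS(\K)$.
\end{itemize}
The second axiom is well known to be equivalent to its version for chains. From now on $\LS(\K)\leq\kappa$.

\begin{definition}
An ordinal $\delta$ is a \emph{depth} for $\K$ if for every $N\in\K$ and every module $M$,
\[
M\equiv_\delta N\Longrightarrow M\in\K\qquad\text{and}\qquad M\prec_\delta N\Longrightarrow M\lek N.
\]
\end{definition}

\begin{example}\label{sentence}
A sentence $\psi\in\cL_{\kappa^+,\omega}$ lies in a small fragment $F$. The AEC given by $\psi$ consists of the modules satisfying $\psi$, ordered by $F$-elementarity. Any bound on the quantifier ranks in $F$ is a depth for it. So it has a depth $\delta<\kappa^+$.
\end{example}

Kueker \cite{Kue} showed that AECs are closed under $\cL_{\infty,\kappa^+}$-equivalence, and Shelah and Villaveces \cite{SV} showed that bounded quantifier rank suffices. The next proof adapts their ideas. We include it because we need the stated bound.

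\begin{proposition}\label{depth}
$\K$ has a depth $\delta<(2^\kappa)^+$.
\end{proposition}

\begin{proof}
Call a sequence $A_0\subseteq A_1\subseteq\dots\subseteq A_n$ of small members of $\K$ \emph{bad} if $n\geq1$, $A_0\not\lek A_1$, and $A_i\lek A_{i+2}$ whenever $i+2\leq n$. There is no infinite sequence with these properties. Indeed, its union $A$ would satisfy $A_0\lek A$ and $A_1\lek A$, against coherence. So each bad sequence has an ordinal rank, namely the least ordinal above the ranks of its bad one-step extensions. Up to isomorphism there are at most $2^\kappa$ bad sequences. Hence all ranks are less than some $\gamma<(2^\kappa)^+$.

Let $M$ be any module. A small submodule $A\in\K$ is \emph{$\alpha$-strong} in $M$ if for every $\beta<\alpha$, each small subset of $M$ lies in a $\beta$-strong submodule $A'$ with $A\lek A'$. We make three observations.
\begin{itemize}
\item[$(*)_1$] If $A\lek M\in\K$ and $A$ is small, then $A$ is $\alpha$-strong for all $\alpha$.
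\end{itemize}
This follows by induction from the L\"owenheim--Skolem and coherence axioms.
\begin{itemize}
\item[$(*)_2$] If $A_0\subseteq A_1$ are both $\gamma$-strong in $M$, then $A_0\lek A_1$.
\end{itemize}
It suffices to see that a bad sequence whose last two terms $A_{n-1},A_n$ are $\alpha$-strong in $M$ has rank $\geq\alpha$. Given $\beta<\alpha$, choose a $\beta$-strong $A_{n+1}\supseteq A_n$ with $A_{n-1}\lek A_{n+1}$. By induction, the extended sequence has rank $\geq\beta$.
\begin{itemize}
\item[$(*)_3$] If $A$ is $\alpha$-strong in $M$, and $f$ is a $(2\cdot\alpha)$-isomorphism from $M$ to $N$ with domain $A$, then $f(A)$ is $\alpha$-strong in $N$.
\end{itemize}
Let $\beta<\alpha$ and let $X\subseteq N$ be small. Extend $f$ to a $(2\cdot\beta+1)$-isomorphism $f_1$ whose range contains $X$. Choose a $\beta$-strong $A'$ containing the domain of $f_1$ with $A\lek A'$. Now extend $f_1$ to a $(2\cdot\beta)$-isomorphism with domain $A'$, and use induction.

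Put $\delta:=2\cdot\gamma+2$, and let $N\in\K$. Suppose $M\equiv_\delta N$. By the same two extension steps, together with $(*)_1$ and $(*)_3$, each small subset of $M$ lies in a $\gamma$-strong submodule. By $(*)_2$ these submodules form a $\lek$-directed family, so $M\in\K$.

Suppose moreover that $M\prec_\delta N$, and let $A\lek M$ be small. By $(*)_1$ and $(*)_3$, it is $\gamma$-strong in $N$. Choose a small $A'\lek N$ containing $A$. Then $A\lek A'$ by $(*)_1$ and $(*)_2$, so $A\lek N$. As $M$ is the directed union of such $A$, we get $M\lek N$.
\end{proof}

\subsection{Pure extensions split up to equivalence}

In this subsection $\delta$ is any ordinal, and $\chi:=\beth_{\delta+1}(\kappa)$. Sabbagh proved that if $M$ is pure in $N$, then $N$ is elementarily equivalent to $M\oplus N/M$ (see \cite[Chapter 2]{Pr}). We need an infinitary form of this.

Let $\pi:N\to Y$ be an epimorphism with kernel $M$. A \emph{section} over a submodule $X\subseteq Y$ is a homomorphism $s:X\to N$ with $\pi s=\mathrm{id}_X$. For small $X$, such a section is \emph{$\alpha$-extendible} if for all $\beta<\alpha$ and all small submodules $X'\supseteq X$ of $Y$, it extends to a $\beta$-extendible section over $X'$. We define $\alpha$-extendible homomorphisms $X\to M$ in the same way.

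\begin{theorem}\label{split}
Assume that $M$ is $\chi^+$-pure in $N$, and let $A\subseteq N$ be a small submodule. Then there is a $\delta$-extendible section $s$ over $\pi(A)$. For any such $s$, the map
\[
f_s:\ a\longmapsto\big(a-s\pi(a),\,\pi(a)\big)\qquad(a\in A)
\]
is a $\delta$-isomorphism from $N$ to $M\oplus Y$.
\end{theorem}

\begin{proof}
The following two statements hold by induction on $\alpha$.
\begin{itemize}
\item[$\bullet_1$] The difference of two $\alpha$-extendible sections over $X$ is an $\alpha$-extendible homomorphism $X\to M$. The sum of such a section and such a homomorphism is an $\alpha$-extendible section.
\item[$\bullet_2$] If $f:X''\to X'$ is an $\alpha$-isomorphism from $Y$ to $Y$, and $h:X'\to M$ is $\alpha$-extendible, then so is $hf$.
\end{itemize}

\begin{claim}
Let $\alpha\leq\delta$, and let $X\subseteq Y$ be a small submodule. There is a submodule $X^\alpha\supseteq X$ of $Y$ with $|X^\alpha|\leq\chi$, such that every section over $X^\alpha$ restricts to an $\alpha$-extendible section over $X$.
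\end{claim}

\begin{proof}
We use induction on $\alpha$. For $\beta<\alpha$, Fact \ref{bf}(a) gives a family $\cX_\beta$ of at most $\chi$ small submodules with the following property: every small submodule $X''\supseteq X$ is mapped onto a member of $\cX_\beta$ by a $\beta$-isomorphism from $Y$ to $Y$ which fixes $X$ pointwise. Let
\[
X^\alpha:=X+\sum\{(X')^\beta:\beta<\alpha,\ X'\in\cX_\beta\}.
\]
Let $s$ be a section over $X^\alpha$, let $\beta<\alpha$, and let $X''\supseteq X$ be small. Choose $f:X''\to X'\in\cX_\beta$ as above. By purity there is a section $t$ over $X^\alpha+(X'')^\beta$. By induction, $s\rest X'$, $t\rest X'$ and $t\rest X''$ are $\beta$-extendible. By $\bullet_1$ and $\bullet_2$,
\[
t\rest X''+(s-t)\circ f
\]
is a $\beta$-extendible section over $X''$. It agrees with $s$ on $X$.
\end{proof}

By purity there is a section over $\pi(A)^\delta$. This proves the first assertion.

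For the second, we show by induction on $\alpha$ that $f_s$ is an $\alpha$-isomorphism whenever $s$ is $\alpha$-extendible. Clearly $f_s$ is an injective homomorphism. Let $\beta<\alpha$. To enlarge the domain to $A'\supseteq A$, extend $s$ to a $\beta$-extendible section over $\pi(A')$. To make the range contain $M'\oplus X'$, where $M'\subseteq M$ and $X'\supseteq\pi(A)$ are small, extend $s$ to a $\beta$-extendible section $s'$ over $X'$, and use the domain $A+M'+s'(X')$. This works because $f_{s'}(m+s'(y))=(m,y)$.
\end{proof}

\begin{corollary}\label{absorb}
Let $M$ be $\chi^+$-pure in $N$, and let $Y:=N/M$.
\begin{enumerate}[(a)]
\item If $M\subseteq P\subseteq N$ and $P/M\prec_\delta Y$, then $P\prec_\delta N$.
\item If $M\prec_\delta N$, then $M\prec_\delta M\oplus Y'$ for every $Y'\prec_\delta Y$.
\item If $M\prec_\delta N$, then $N\prec_\delta N\oplus Y$.
\end{enumerate}
\end{corollary}

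\begin{proof}
(a) Let $A\subseteq P$ be small, and take $s$ as in Theorem \ref{split}. It is also $\delta$-extendible for $P\to P/M$. So $f_s$ is a $\delta$-isomorphism both from $P$ to $M\oplus P/M$ and from $N$ to $M\oplus Y$. As $M\oplus P/M\prec_\delta M\oplus Y$, the identity of $A$ is a $\delta$-isomorphism from $P$ to $N$.

(b) For $A\subseteq M$ the map $f_s$ is the identity. Hence $M\prec_\delta M\oplus Y$. Now use $M\oplus Y'\prec_\delta M\oplus Y$.

(c) By (b) and Fact \ref{bf}(c), we have $M\oplus Y\prec_\delta(M\oplus Y)\oplus Y$. So each $f_s$ is a $\delta$-isomorphism from $N$ to $(M\oplus Y)\oplus Y$. By Fact \ref{bf}(c), it is also one from $N\oplus Y$ to $(M\oplus Y)\oplus Y$. The assertion follows.
\end{proof}

\begin{lemma}\label{sums}
Let $\delta$ be a depth for $\K$ and let $M\in\K$. Assume $M\prec_\delta M\oplus Y_i$ for all $i\in I$. Then the modules $M_J:=M\oplus\bigoplus_{i\in J}Y_i$, for $J\subseteq I$, belong to $\K$. Moreover, $J\subseteq J'$ implies $M_J\lek M_{J'}$.
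\end{lemma}

\begin{proof}
For finite $J\subseteq J'$, Fact \ref{bf}(c) and induction give $M\prec_\delta M_J\prec_\delta M_{J'}$. So $M_J\lek M_{J'}$. The general case follows by taking directed unions.
\end{proof}

\section{Unions of direct summands}

This section and the next are purely algebraic. The main result here is Theorem \ref{structure}, which provides the structure side of the main gap.

\begin{hypothesis}\label{hyp}
Let $\nu\geq\kappa$ and $\mu:=2^\nu$. Let $\cS$ be a set of at most $\mu$ modules, each of cardinality $\leq\nu$, and let $S$ be their direct sum. In this section ``pure'' means $\nu^+$-pure.
\end{hypothesis}

\begin{definition}
\begin{enumerate}[(1)]
\item $S$ has the \emph{union property} if the union of every chain of direct summands of $S^{(\mu)}$ is a direct summand.
\item A module $Y$ is \emph{$\cS$-flat} if for each submodule $X$ with $|X|\leq\nu$, the inclusion $X\to Y$ factors through a member of $\cS$.
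\end{enumerate}
\end{definition}

The same condition on summands, imposed on all of $\Add(S)$, was studied by Angeleri H\"ugel and Saor\'{\i}n \cite{AS}, who related it to the splitting of direct limits. For us it is essential that only the single module $S^{(\mu)}$ is involved.

Every module in $\Add(S)$ of cardinality $\leq\mu$ is a summand of $S^{(\mu)}$. So under the union property, its summands are closed under unions of chains. By Iwamura's lemma, they are then closed under directed unions.

\begin{lemma}\label{flat}
If $Y$ is $\cS$-flat and $Z$ is pure in $Y$, then $Z$ and $Y/Z$ are $\cS$-flat.
\end{lemma}

\begin{proof}
Let $X\subseteq Z$ have cardinality $\leq\nu$, and factor its inclusion as $X\xrightarrow{h}A\xrightarrow{g}Y$ with $A\in\cS$. That $g$ is a homomorphism with $gh=\mathrm{id}_X$ is expressed by at most $\nu$ equations with constants in $Z$. So $g$ can be chosen with values in $Z$.

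If $X\subseteq Y/Z$ has cardinality $\leq\nu$, take a section $s$ over $X$ and factor the inclusion $s(X)\to Y$.
\end{proof}

\begin{lemma}\label{base}
Assume the union property. Then every $\cS$-flat module $Y$ with $|Y|\leq\mu$ belongs to $\Add(S)$.
\end{lemma}

\begin{proof}
Write $Y=\{y_i:i<\mu\}$. For finite $u\subseteq\mu$ we choose, by induction on $|u|$, a factorization
\[
Y_u\xrightarrow{h_u}A_u\xrightarrow{g_u}Y\qquad(A_u\in\cS)
\]
of the inclusion of $Y_u:=\sum_{i\in u}Ry_i+\sum_{v\subsetneq u}g_v(A_v)$. Let $F:=\bigoplus_uA_u$, and let $g:F\to Y$ be the epimorphism induced by the $g_u$. Put
\[
F_u:=\bigoplus_{v\subsetneq u}A_v,\qquad Z_u:=\{x-h_ug(x):x\in F_u\}.
\]
Then $Z_u$ is a summand of $F$, with the sum of the remaining $A_v$ as a complement. Also
\[
F_u\cap\ker g\subseteq Z_u\subseteq(F_u\oplus A_u)\cap\ker g.
\]
So $\ker g$ is the directed union of the $Z_u$. Hence it is a summand of $F$, and $Y\in\Add(S)$.
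\end{proof}

\begin{lemma}\label{chains}
Assume the union property, and let $Y$ be $\cS$-flat. Then the union of a chain of pure submodules of $Y$ is pure.
\end{lemma}

\begin{proof}
Consider a system of at most $\nu$ equations with constants in the union, and a solution in $Y$. The constants lie in the union of a subchain $(Z_j)_{j\in J}$ with $|J|\leq\nu$. Since $\mu^\nu=\mu$, closing off in $\nu^+$ steps yields a pure submodule $Y'$ of cardinality $\leq\mu$ which contains the solution, and such that each $Z_j\cap Y'$ is pure in $Y$.

By Lemmas \ref{flat} and \ref{base}, the modules $Y'$ and $Y'/(Z_j\cap Y')$ belong to $\Add(S)$. By Fact \ref{pure}(b), each $Z_j\cap Y'$ is a summand of $Y'$. Hence so is their union. Projecting the solution onto it gives a solution in $\bigcup_jZ_j$.
\end{proof}

\begin{theorem}\label{structure}
Assume the union property. Then every $\cS$-flat module $Y$ is a direct sum of members of $\Add(S)$ of cardinality $\leq\mu$.
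\end{theorem}

\begin{proof}
We build a continuous increasing chain of pure submodules $Y_\alpha$, starting with $0$ and ending with $Y$. Limit stages are handled by Lemma \ref{chains}. If $Y_\alpha\neq Y$, choose a non-zero pure submodule $Y_{\alpha+1}/Y_\alpha$ of $Y/Y_\alpha$ of cardinality $\leq\mu$. Then $Y_{\alpha+1}$ is pure in $Y$ by Fact \ref{pure}(a).

By Lemmas \ref{flat} and \ref{base}, we have $Y_{\alpha+1}/Y_\alpha\in\Add(S)$. So $Y_\alpha$ is a summand of $Y_{\alpha+1}$, and $Y\cong\bigoplus_\alpha Y_{\alpha+1}/Y_\alpha$.
\end{proof}

\section{Modules built on two trees}

We keep Hypothesis \ref{hyp}, and assume throughout this section that $S$ does \emph{not} have the union property.

\begin{definition}
A module is \emph{locally in $\Add(S)$} if it is the union of a directed family of submodules from $\Add(S)$, each of which is a direct summand of all larger members of the family.
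\end{definition}

Direct sums of such modules are again locally in $\Add(S)$. Our aim is the following.

\begin{theorem}\label{many}
Let $\lambda\geq\mu^{+4}$, and let $A$ be a module with $|A|\leq\mu$. There are modules $G_\xi$, for $\xi<\lambda$, each locally in $\Add(S)$ and of cardinality $\leq\lambda$, such that the modules
\[
M_J:=A\oplus S^{(\lambda)}\oplus\bigoplus_{\xi\in J}G_\xi\qquad(J\subseteq\lambda)
\]
are pairwise non-isomorphic.
\end{theorem}

Gluing along ladders, and recovering a stationary set from the result, is the classical method of Eklof and Shelah (see \cite{EM}). Relations involving several ladders at once were used by Shelah \cite{Sh:883} to build $\aleph_n$-free groups. Here one of the two ladders serves as a label. It prevents the larger $G_\xi$ from obscuring the invariants of the smaller ones.

\subsection{The construction}

\begin{notation}
Let $B:=S^{(\mu)}$. Let $\sigma$ be the least length of a well-ordered chain $(B_j)_{j<\sigma}$ of summands of $B$ whose union $C$ is not a summand. Then $\sigma$ is an infinite regular cardinal, and $\sigma\leq\mu$. By minimality we may replace $B_j$ by $\sum_{i<j}B_i$. So we assume that the chain is continuous and $B_0=0$.

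Fix retractions $r_j:B\to B_j$ and decompositions $B_{j+1}=B_j\oplus C_j$. Thus $B_j=\bigoplus_{i<j}C_i$ and $C=\bigoplus_{j<\sigma}C_j$.

A \emph{branch} is a sequence $\eta$ of ordinals of length $\sigma$. Its \emph{nodes} are the sequences $\eta[j]:=\eta\rest(j+1)$, for $j<\sigma$. We use the same notation for the initial segments of a node.
\end{notation}

\begin{definition}
Let $\Lambda$ and $\Gamma$ be sets of branches. The \emph{indices arising from} a pair $(\eta,\zeta)\in\Lambda\times\Gamma$ are
\[
(\eta,\zeta),\qquad(\eta[j],\zeta),\qquad(\eta,\zeta[j])\qquad(j<\sigma).
\]
Note that different pairs may give rise to the same index. Take one copy of $B$ for each index of the first kind, and one copy of $C_j$ for each index of the other two kinds. Write $[b;u,v]$ for the element $b$ of the copy with index $(u,v)$. We define $G(\Lambda,\Gamma)$ as the direct sum of these copies, modulo the relations
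\begin{equation}\label{rel}
[c;\eta,\zeta]=[c;\eta[j],\zeta]+[c;\eta,\zeta[j]]
\end{equation}
for $(\eta,\zeta)\in\Lambda\times\Gamma$, $j<\sigma$ and $c\in C_j$.
\end{definition}

Write $G:=G(\Lambda,\Gamma)$. For $W\subseteq\Lambda\times\Gamma$, define $G_W$ in the same way, using only the indices and relations arising from pairs in $W$.

The natural map $G_W\to G$ is injective. Indeed, a sum of relators \eqref{rel} is determined by its coordinates at the indices $(\eta,\zeta)$. If these vanish outside $W$, it is a sum of relators arising from $W$. So we regard $G_W$ as a submodule of $G$.

\begin{lemma}\label{local}
$G$ is locally in $\Add(S)$.
\end{lemma}

\begin{proof}
$G$ is the directed union of the $G_W$ with $W$ finite. Let $W$ be finite, let $(\eta,\zeta)\notin W$, and put $W':=W\cup\{(\eta,\zeta)\}$. It suffices to show that $G_{W'}=G_W\oplus Q$ for some $Q\in\Add(S)$.

Choose $k<\sigma$ such that no index $(\eta,\zeta[j])$ with $j\geq k$ arises from $W$. The new relations with $j\geq k$ merely eliminate the generators with these indices. So $G_{W'}$ is obtained from $G_W$ in two steps. First we add a direct sum of copies of various $C_j$. Then we take the pushout with $B$ along a homomorphism defined on $B_k$. As $B_k$ is a summand of $B$, the second step adds a direct summand isomorphic to $B/B_k$.
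\end{proof}

\subsection{Separated pairs}

\begin{definition}
A pair $(U,V)$ of submodules of a module $M$ is \emph{separated} in $M$ if some homomorphism $p:M\to M/(U\cap V)$ vanishes on $U$ and agrees with the quotient map on $V$.
\end{definition}

\begin{remark}\label{sep}
If $U\subseteq V$ or $V\subseteq U$, then $(U,V)$ is separated. A pair $(\bigoplus_iU_i,\bigoplus_iV_i)$ is separated in $\bigoplus_iM_i$ if and only if each $(U_i,V_i)$ is separated in $M_i$.
\end{remark}

Fix a large regular cardinal $\Theta$ and a well-ordering $<^*$ of $H(\Theta)$. A \emph{suitable model} is an elementary submodel of $(H(\Theta),\in,<^*)$ which includes $\mu+1$, and has $R$, $B$ and $(B_j,C_j,r_j)_{j<\sigma}$ as elements. It therefore includes $R$ and $B$. If it contains a branch or a node, it contains all its initial segments. The intersection of two suitable models is suitable.

If $\fM$ is suitable and $\Lambda,\Gamma\in\fM$, then by elementarity $G\cap\fM$ is the submodule generated by the elements $[b;u,v]$ with $u,v\in\fM$. We say that $\fM$ \emph{catches} a branch $\eta$ if all nodes of $\eta$ are in $\fM$, but $\eta\notin\fM$.

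\begin{lemma}\label{retract}
Let $\fM$ be suitable with $\Lambda,\Gamma\in\fM$. Assume that $\fM$ catches no branch of $\Lambda$. Then there is a retraction $e$ of $G$ onto $G_{(\Lambda\cap\fM)\times\Gamma}$ which sends each $[b;u,v]$ to a sum of generators with the same second coordinate $v$.
\end{lemma}

\begin{proof}
By elementarity, a node of a branch of $\Lambda$ which lies in $\fM$ is a node of a branch of $\Lambda\cap\fM$. So $G_{(\Lambda\cap\fM)\times\Gamma}$ is generated by the $[b;u,v]$ with $u\in\fM$. Let $e$ fix these generators.

For $u\notin\fM$, let $k(u)$ be the least $k$ with $u[k]\notin\fM$. It exists by our assumption. If $v$ is a node, put $e[b;u,v]:=0$. If $v$ is a branch, write $r_{k(u)}(b)=\sum_{i<k(u)}c_i$ with $c_i\in C_i$, and put
\[
e[b;u,v]:=\sum_{i<k(u)}[c_i;u[i],v].
\]
We check that $e$ respects \eqref{rel}. This is clear for $\eta\in\fM$. Let $\eta\notin\fM$, so that the last term of \eqref{rel} goes to $0$. If $j<k(\eta)$, the other two terms both go to $[c;\eta[j],\zeta]$. If $j\geq k(\eta)$, then $\eta[j]\notin\fM$ and $k(\eta[j])=k(\eta)$. So again they have the same image.
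\end{proof}

The next result is the key point of the section.

\begin{proposition}\label{invariant}
Let $\fM,\fN$ be suitable models with $\fN\in\fM$. Assume that $\Lambda,\Gamma\in\fM\cap\fN$ and $\Lambda\subseteq\fN$. Then the following are equivalent:
\begin{enumerate}[(a)]
\item $(G\cap\fN,G\cap\fM)$ is not separated in $G$;
\item $\fM$ catches a branch of $\Lambda$, and $\fN$ catches a branch of $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $U:=G\cap\fN$ and $V:=G\cap\fM$. Since $\Lambda\subseteq\fN$, the module $U$ is generated by the $[b;u,v]$ with $v\in\fN$. Also, $U\cap V$ is generated by those with $u,v\in\fM\cap\fN$. There are three cases.

\medskip
\textbf{Case 1: $\fN$ catches no branch of $\Gamma$.}

By Lemma \ref{retract} with the coordinates interchanged, there is a retraction $e:G\to U$. As $G,U\in\fM$, we may take $e\in\fM$. Then $e(V)\subseteq U\cap V$. So the map $x\mapsto x-e(x)+(U\cap V)$ shows that $(U,V)$ is separated.

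\medskip
\textbf{Case 2: $\fM$ catches no branch of $\Lambda$.}

Let $e:G\to G':=G_{(\Lambda\cap\fM)\times\Gamma}$ be given by Lemma \ref{retract}. For a node or branch $v$, let $\varepsilon(v):=1$ if $v$ or some $v[i]$ lies in $\fM\setminus\fN$. Otherwise let $\varepsilon(v):=0$. Define $p':G'\to G/(U\cap V)$ by
\[
p'[b;u,v]:=\varepsilon(v)\,[b;u,v]+(U\cap V).
\]
We check \eqref{rel} for $\eta\in\Lambda\cap\fM$. This is clear if $\varepsilon(\zeta)=\varepsilon(\zeta[j])$. Otherwise $\varepsilon(\zeta)=1$ and $\varepsilon(\zeta[j])=0$. Then $\zeta$ or one of its later nodes is in $\fM$. So $\zeta[j]\in\fM$, and hence $\zeta[j]\in\fN$ too. Thus the last term of \eqref{rel} lies in $U\cap V$, and the relation is respected.

Let $p:=p'e$. If $v\in\fN$ then $\varepsilon(v)=0$. As $e$ preserves second coordinates, $p$ vanishes on $U$. Now let $u,v\in\fM$. Then $e$ fixes $[b;u,v]$, and either $\varepsilon(v)=1$ or $[b;u,v]\in U\cap V$. So $p$ agrees with the quotient map on $V$, and $(U,V)$ is separated.

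\medskip
\textbf{Case 3: $\fM$ catches $\eta\in\Lambda$, and $\fN$ catches $\zeta\in\Gamma$.}

As $\fN,\Gamma\in\fM$, we may assume that $\zeta\in\fM$. For a node or branch $u\neq\eta$, let $q^\eta_u$ be the identity if $u$ is a node of $\eta$. Otherwise let $q^\eta_u:=r_k$, where $k$ is least with $u(k)\neq\eta(k)$. Define $q^\zeta_v$ similarly. We define $h:G\to C$ by
\[
h[b;u,v]:=\begin{cases}
q^\eta_u(b)&\text{if }u\neq\eta\text{ and }v=\zeta,\\
-q^\zeta_v(b)&\text{if }u=\eta\text{ and }v\neq\zeta,\\
0&\text{otherwise.}
\end{cases}
\]
Let us check the relations. For the pair $(\eta,\zeta)$, relation \eqref{rel} becomes $0=c-c$. Consider a pair $(\eta',\zeta)$ where $\eta'$ first differs from $\eta$ at $k$. The relation becomes $r_k(c)=c$ if $j<k$, and $r_k(c)=r_k(c)$ if $j\geq k$. Both are true. The pairs $(\eta,\zeta')$ are symmetric, and for all other pairs every term goes to $0$. So $h$ is well defined.

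Since $\eta\notin\fM$ and $\zeta\notin\fN$, the map $h$ vanishes on $U\cap V$. Let $\bar h:G/(U\cap V)\to C$ be the induced map.

Suppose that $p$ witnesses separation. For $c\in C_j$ we have $[c;\eta[j],\zeta]\in V$ and $[c;\eta,\zeta[j]]\in U$. So \eqref{rel} gives
\[
\bar hp[c;\eta,\zeta]=h[c;\eta[j],\zeta]=c.
\]
Thus $b\mapsto\bar hp[b;\eta,\zeta]$ is a retraction of $B$ onto $C$, a contradiction.
\end{proof}

\subsection{Many non-isomorphic modules}

We use Shelah's theorem that the approachability ideal contains stationary sets of a prescribed cofinality.

\begin{fact}[Shelah {\cite[\S1]{Sh:420}}; see also {\cite[\S3]{Eis}}]\label{approach}
Let $\sigma,\tau$ be regular with $\sigma^{++}<\tau$. There are a stationary set $E^\tau\subseteq\tau$, strictly increasing cofinal maps $\eta^\tau_\alpha:\sigma\to\alpha$ for $\alpha\in E^\tau$, and a sequence $(a^\tau_\beta)_{\beta<\tau}$, such that every proper initial segment of $\eta^\tau_\alpha$ equals $a^\tau_\beta$ for some $\beta<\alpha$.
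\end{fact}

Suppose that a suitable model $\fM$ contains these objects. Then:
\begin{itemize}
\item[$(\dagger)$] if $\fM\cap\tau=\alpha\in E^\tau$, then $\fM$ catches $\eta^\tau_\alpha$, and it catches no other $\eta^\tau_{\alpha'}$.
\end{itemize}
Indeed, the nodes of $\eta^\tau_\alpha$ are in $\fM$, while its supremum $\alpha$ is not. If $\alpha'<\alpha$, then $\eta^\tau_{\alpha'}\in\fM$. If $\alpha'>\alpha$, then some value of $\eta^\tau_{\alpha'}$ is outside $\fM$.

\begin{proof}[Proof of Theorem \ref{many}]
We choose a regular $\theta$ with $\mu^{+3}\leq\theta<\lambda$, and triples $(T_\xi,\tau_\xi,E_\xi)$ for $\xi<\lambda$, such that:
\begin{itemize}
\item[$\bullet_1$] $\tau_\xi$ is regular, and $\theta<\tau_\xi\leq\lambda$;
\item[$\bullet_2$] $T_\xi\subseteq E^\theta$ and $E_\xi\subseteq E^{\tau_\xi}$ are stationary;
\item[$\bullet_3$] if $\xi\neq\xi'$, then either $T_\xi\cap T_{\xi'}=\emptyset$, or else $\tau_\xi=\tau_{\xi'}$ and $E_\xi\cap E_{\xi'}=\emptyset$.
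\end{itemize}
If $\lambda$ is regular, let $\theta:=\mu^{+3}$, $T_\xi:=E^\theta$ and $\tau_\xi:=\lambda$. By Solovay's theorem, split $E^\lambda$ into $\lambda$ stationary sets $E_\xi$.

If $\lambda$ is singular, let $\theta:=(\mu+\cf\lambda)^{+3}$. Choose regular cardinals $\tau^i>\theta$, for $i<\cf\lambda$, cofinal in $\lambda$. Choose disjoint stationary sets $T^i\subseteq E^\theta$, and split each $E^{\tau^i}$ into $\tau^i$ stationary pieces. Use all triples $(T^i,\tau^i,E)$, where $E$ is one of the pieces of $E^{\tau^i}$. There are $\lambda$ of them.

In both cases, put
\[
\Lambda_\xi:=\{\eta^\theta_\alpha:\alpha\in T_\xi\},\quad
\Gamma_\xi:=\{\eta^{\tau_\xi}_\beta:\beta\in E_\xi\},\quad
G_\xi:=G(\Lambda_\xi,\Gamma_\xi).
\]
Then $|G_\xi|\leq\lambda$, and $G_\xi$ is locally in $\Add(S)$ by Lemma \ref{local}.

Suppose that $f:M_J\to M_{J'}$ is an isomorphism and $\xi\in J\setminus J'$. Let $x$ be a finite list of all the data: $f$, $\xi$, $J$, $J'$, $A$, $S$, the sequence of triples, and the family of objects chosen by Fact \ref{approach}. By stationarity there is a suitable $\fN$ such that
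\[
x\in\fN,\qquad\theta+1\subseteq\fN,\qquad|\fN|<\tau_\xi,\qquad\fN\cap\tau_\xi\in E_\xi.
\]
Then there is a suitable $\fM$ such that $x,\fN\in\fM$ and $\fM\cap\theta\in T_\xi$.

Call a module $P$ \emph{good} if $(P\cap\fN,P\cap\fM)$ is separated in $P$. As $f\in\fM\cap\fN$, the module $M_J$ is good if and only if $M_{J'}$ is. The trace of either model on $M_J$ or $M_{J'}$ is the direct sum of its traces on $A$, on the copies of $S$, and on the copies of the $G_{\xi'}$. By Remark \ref{sep}, we may examine these summands one at a time.

For $A$, for a copy of $S$, and for the copy of $G_{\xi'}$ with $\xi'\notin\fM\cap\fN$, either one trace is $0$ or both are the whole summand. So these are good. For $\xi'\in\fM\cap\fN$ we have $\Lambda_{\xi'}\subseteq\fN$, so Proposition \ref{invariant} applies. By $(\dagger)$ and $\bullet_3$, it shows that $G_{\xi'}$ is good if and only if $\xi'\neq\xi$. Hence $M_{J'}$ is good and $M_J$ is not, a contradiction.
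\end{proof}

\section{On the main gap}

We now prove the two theorems from the introduction.

\begin{notation}
Let $\delta<(2^\kappa)^+$ be a depth for $\K$, given by Proposition \ref{depth}. For a sentence of $\cL_{\kappa^+,\omega}$ we take $\delta<\kappa^+$, as in Example \ref{sentence}. Set
\[
\chi:=\beth_{\delta+1}(\kappa),\qquad\nu:=2^\chi,\qquad\mu:=2^\nu.
\]
As $\mu\leq\beth_{\kappa+\delta+3}$, this cardinal satisfies the bounds in Theorem \ref{main}.
\end{notation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N\in\K$. We show that either $N$ is a direct sum of modules of cardinality $\leq\mu$, or (B) holds.

By Fact \ref{bf}(b), there is a $\chi^+$-pure $A\prec_\delta N$ with $|A|\leq\nu$. Then $A\in\K$. Let $\cS$ consist of one representative of each isomorphism type of modules $Y$ with
\[
|Y|\leq\nu\qquad\text{and}\qquad A\prec_\delta A\oplus Y.
\]
So Hypothesis \ref{hyp} holds. Every subset of $N/A$ of cardinality $\leq\nu$ lies in some $Y\prec_\delta N/A$ with $|Y|\leq\nu$. By Corollary \ref{absorb}(b), such a $Y$ is isomorphic to a member of $\cS$. Hence $N/A$ is $\cS$-flat.

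\medskip
\textbf{Case 1: $S$ has the union property.}

Choose a $\nu^+$-pure submodule $A'\supseteq A$ of $N$ with $|A'|\leq\mu$. By Fact \ref{pure}(a) and Lemma \ref{flat}, the module $N/A'$ is $\cS$-flat. By Theorem \ref{structure}, it is a direct sum of members of $\Add(S)$ of cardinality $\leq\mu$. By Fact \ref{pure}(b), $N\cong A'\oplus N/A'$. This is a decomposition of the required kind.

\medskip
\textbf{Case 2: $S$ does not have the union property.}

Let $\lambda\geq\mu^{+4}$ and $P:=A\oplus S^{(\lambda)}$. As $S\neq0$, we have $|P|=\lambda$. By Lemma \ref{sums}, $P\in\K$ and $P\lek P\oplus S^{(\lambda)}$.

Let $Q\in\Add(S)$ with $|Q|\leq\lambda$. Eilenberg's trick gives $Q\oplus S^{(\lambda)}\cong S^{(\lambda)}$. So $P\oplus Q\cong P$, and both $P$ and $P\oplus Q$ are strong submodules of $P\oplus Q\oplus S^{(\lambda)}$. By coherence, $P\lek P\oplus Q$. Applying this to $P\oplus Q$ in place of $P$, we get $P\oplus Q\lek P\oplus Q'$ whenever $Q$ is a summand of $Q'\in\Add(S)$ and $|Q'|\leq\lambda$.

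Taking directed unions, we see that $P\oplus G\in\K$ for every $G$ of cardinality $\leq\lambda$ which is locally in $\Add(S)$. In particular, the $2^\lambda$ modules $M_J$ of Theorem \ref{many} belong to $\K$. So (B) holds.

\medskip
It remains to count the models in case (A). There are at most $2^\mu$ isomorphism types of modules of cardinality $\leq\mu$. There are $|\alpha|+\aleph_0$ possible multiplicities $\leq\aleph_\alpha$. This gives the stated bound. If $\alpha$ is the ordinal $2^{2^\mu}+4$, then $\aleph_\alpha\geq\mu^{+4}$ and the bound is less than $\aleph_\alpha$. So (A) and (B) exclude each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conseq}]
(1) Put $\rho:=2^\mu$, and let $\K$ be categorical in $\lambda>\rho+\mu^{+3}$. Then (B) fails, so (A) holds. We need a cancellation property.

\begin{claim}\label{cancel}
Let $A,A',X,X'$ have cardinality $\leq\rho$, and assume $A\oplus X^{(\lambda)}\cong A'\oplus (X')^{(\lambda)}$. Then $A\oplus X^{(\rho)}\cong A'\oplus (X')^{(\rho)}$ and $X^{(\rho)}\cong (X')^{(\rho)}$.
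\end{claim}

\begin{proof}
By closing off, each subset of $\lambda$ of cardinality $\rho$ lies in a set $I$ of cardinality $\rho$ such that the isomorphism maps $A\oplus X^{(I)}$ onto $A'\oplus (X')^{(I)}$. This gives the first assertion. For the second, take two such sets $I_0\subseteq I_1$ with $|I_1\setminus I_0|=\rho$, and pass to the quotients.
\end{proof}

Let $N\in\K$ with $|N|>\rho$. Decompose $N$ as in (A), and collect the summands whose type occurs at most $\rho$ times. We obtain
\[
N\cong N_0\oplus\bigoplus_{t\in T}Y_t^{(\lambda_t)},
\]
where $|N_0|\leq\rho$, $0<|T|\leq\rho$, $Y_t\neq0$, $|Y_t|\leq\mu$, $\lambda_t>\rho$ and $\sum_t\lambda_t=|N|$. Put $A_N:=N_0\oplus\bigoplus_tY_t^{(\rho)}$. Then $|A_N|=\rho$ and $A_N\oplus Y_t^{(\rho)}\cong A_N$. By Fact \ref{bf}(d),
\[
A_N\oplus Y_t^{(\lambda')}\in\K\quad\text{for every }t\in T\text{ and every cardinal }\lambda'.
\]
Let $(A,X)$ be one of the pairs $(A_N,Y_t)$ obtained from the model of cardinality $\lambda$. So $A\oplus X^{(\lambda')}$ is a member of $\K$ of cardinality $\lambda'$, for each $\lambda'>\rho$.

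For arbitrary $N$ and $t$ as above, categoricity gives $A_N\oplus Y_t^{(\lambda)}\cong A\oplus X^{(\lambda)}$. By Claim \ref{cancel}, $A_N\cong A$ and $Y_t^{(\rho)}\cong X^{(\rho)}$. Hence $Y_t^{(\lambda_t)}\cong X^{(\lambda_t)}$, and
\[
N\cong A_N\oplus\bigoplus_tY_t^{(\lambda_t)}\cong A\oplus X^{(|N|)}.
\]
So $\K$ is categorical in every cardinal above $\rho$.

(2) Choose a $\chi^+$-pure $A\prec_\delta N$ with $|A|\leq\nu$, and let $Y:=N/A\neq0$. By Corollary \ref{absorb}(c) and Lemma \ref{sums}, $N\lek N\oplus Y^{(\lambda)}$ for all $\lambda$.

(3) Let $M\lek N$ with $|M|=\lambda$. Choose a $\chi^+$-pure submodule $M'\supseteq M$ of $N$ of cardinality $\lambda$. Note that $\chi^\kappa=\chi$. So for each $a\in N$, Fact \ref{bf}(b) gives a submodule $P_a\supseteq M'+Ra$ with
\[
P_a/M'\prec_\delta N/M'\qquad\text{and}\qquad|P_a/M'|\leq\chi.
\]
By Corollary \ref{absorb}(a), $P_a\lek N$. By coherence, $M\lek P_a$. By Fact \ref{pure}(b), $P_a=M'\oplus X_a$ with $|X_a|\leq\chi$. Write $a=m_a+x_a$ accordingly.

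Suppose that $m_a=m_b$ and $(X_a,x_a)\cong(X_b,x_b)$. Then an isomorphism $P_a\to P_b$ fixes $M$ and sends $a$ to $b$. So $a$ and $b$ have the same Galois type over $M$. Hence $N$ realizes at most $\lambda\cdot2^\chi=\lambda$ types over $M$. Finally, under amalgamation any set of types over $M$ is realized in a single extension.
\end{proof}

Returning to the properties studied in \cite{AGS}, we see that a single large example already decides on which side of the gap a class lies.

\begin{corollary}
Assume that $\K$ contains a module of cardinality $>2^\mu$ which is Hopfian, co-Hopfian or indecomposable. Then $\dot I(\lambda,\K)=2^\lambda$ for all $\lambda\geq\mu^{+4}$.
\end{corollary}

\begin{proof}
In case (A), every member of cardinality $>2^\mu$ has a summand $Y^{(\omega)}$ with $Y\neq0$. This rules out all three properties.
\end{proof}

Problem \ref{prob} was also posed for sentences with infinite strings of quantifiers. We have not settled that case, and the dichotomy of Theorem \ref{main} does not extend to it as stated.

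\begin{example}
The torsion-free abelian groups which are Hausdorff and complete in the $p$-adic topology are the models of a sentence of $\cL_{\omega_1,\omega_1}$. Such a group $G$ is determined by the dimension of $G/pG$, so (B) fails. None of them is a direct sum of infinitely many non-zero groups, so (A) fails too.
\end{example}

\begin{question}
Is there a main gap for the modules satisfying a sentence of $\cL_{\infty,\infty}$, if suitable completions of direct sums are allowed on the structure side?
\end{question}

\end{document}
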